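\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\sfS}{\mathsf{S}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Hess}{\mathrm{Hess}\,}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\RCD}{\mathrm{RCD}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Evolution Variational Inequalities characterize\\ the limits of Riemannian gradient flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

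\begin{abstract}
We prove that, for $\lambda\ge0$, a densely defined functional on a compact geodesic space generates a gradient flow satisfying the Evolution Variational Inequality with parameter $\lambda$ if and only if it is a Gromov--Hausdorff and $\Gamma$-limit of smooth $\lambda$-convex functions on Riemannian manifolds. The same functionals are exactly the large deviation rate functions of the volume of closed manifolds under a rescaled lower Ricci bound, and their gradient flows are limits of heat flows. For every real $\lambda$ and without compactness, finite configurations of trajectories can be reproduced in a smooth manifold with arbitrary precision. No curvature, dimension or Hilbertian assumption is made on the metric space. The results apply in particular to the entropy on the Wasserstein space over an $\RCD(K,\infty)$ space.
\end{abstract}

\section{Introduction}

In this paper we determine which functionals on metric spaces are limits of smooth convex functions on Riemannian manifolds. We call \emph{energy space} a triple $(X,d,\phi)$, where $(X,d)$ is a complete metric space and $\phi:X\to[0,+\infty]$ is lower semicontinuous, with dense domain $D(\phi)=\{\phi<+\infty\}$.

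\paragraph{Evolution Variational Inequalities and convexity.}
For $\lambda\in\R$ set $\sfE_\lambda(t):=\int_0^te^{\lambda r}\,\dd r$. A \emph{$\lambda$-flow} of $\phi$ is a semigroup $(\sfS_t)_{t\ge0}$ of continuous maps of $X$, with $\sfS_0=\mathrm{id}$ and continuous trajectories, which satisfies the Evolution Variational Inequality (E.V.I.)
\begin{equation}\label{evi}
\frac{e^{\lambda t}}2d^2(\sfS_tx,y)-\frac12d^2(x,y)\le \sfE_\lambda(t)\big(\phi(y)-\phi(\sfS_tx)\big)\qquad\forall\,x\in X,\ y\in D(\phi),\ t>0 .
\end{equation}
There is at most one such flow, $t\mapsto\phi(\sfS_tx)$ is nonincreasing, and
\begin{equation}\label{basic}
d(\sfS_tx,\sfS_ty)\le e^{-\lambda t}d(x,y),\qquad \phi(\sfS_tx)\le\phi(y)+\frac{d^2(x,y)}{2\sfE_\lambda(t)} ;
\end{equation}
see \cite[Prop.~3.1]{DS} and \cite{MS1}.

This formulation goes back to \textsc{Ambrosio--Gigli--Savar\'e} \cite{AGS}. \textsc{Daneri--Savar\'e} \cite{DS} discovered that a $\lambda$-flow forces $\phi$ to be $\lambda$-convex along every geodesic. Combining this with the Eulerian calculus of \textsc{Otto--Westdickenberg} \cite{OW}, they deduced displacement convexity from lower Ricci bounds. Later, the existence of a $K$-flow for the entropy became one of the definitions of $\RCD(K,\infty)$ spaces \cite{AGS2}.

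Convexity alone does not produce a $\lambda$-flow: in non-Euclidean normed spaces even contraction can fail, as shown by \textsc{Ohta--Sturm} \cite{OS}. The E.V.I.\ is therefore commonly read as convexity together with some Riemannian behaviour of the distance. Existence theorems express this behaviour through curvature bounds or angle conditions on $X$ \cite{AGS,Sav,OP,St}, which are sufficient but not necessary. It is also known that \eqref{evi} is stable under variational convergence \cite{AGS2,GMS,MS2}, so that it holds in compact limits of smooth $\lambda$-convex functions. We are concerned with the converse question: do such limits have any further property, or is the E.V.I.\ a complete description of them?

\paragraph{Limits of smooth structures.}
We consider two kinds of smooth objects. For $\lambda\ge0$, a \emph{$\lambda$-convex body} is a compact connected sublevel set $M=\{f\le C\}$ of a smooth function $f\ge0$ on a Riemannian manifold, where $C$ is a regular value and $\Hess f\ge\lambda g$. We endow $M$ with its length distance $d_M$. Its boundary is convex, so shortest paths are geodesics, and by the first variation formula the flow of $-\nabla f$ is a $\lambda$-flow. The objects of the second kind are closed manifolds with a lower Ricci bound, with their normalized volume $\mm$ and their heat flow $\sfH_t$.

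Whenever compact spaces $X_j$ converge to $X$ in the Gromov--Hausdorff sense, we realize the convergence inside one compact metric space $\hat X$. We write $(X_j,d_j,\phi_j)\to(X,d,\phi)$ if moreover, for every $x\in X$,
\begin{equation}\label{gamma}
\liminf_j\phi_j(x_j)\ge\phi(x)\ \text{ for all }X_j\ni x_j\to x,\qquad
\lim_j\phi_j(x_j)=\phi(x)\ \text{ for some }X_j\ni x_j\to x .
\end{equation}
Probability measures $\mm_j$ on $X_j$ satisfy the \emph{large deviation principle} with speed $\Lambda_j\to+\infty$ and rate $\phi$ if, for every $x\in X$,
\begin{equation}\label{ldp}
\lim_{r\downarrow0}\liminf_j\frac{-\log\mm_j(B_r(x))}{\Lambda_j}=\lim_{r\downarrow0}\limsup_j\frac{-\log\mm_j(B_r(x))}{\Lambda_j}=\phi(x).
\end{equation}
Our main result shows that the E.V.I.\ describes the limits of both kinds.

\begin{theorem}\label{main}
Let $\lambda\ge0$ and let $(X,d,\phi)$ be a compact energy space with $\min\phi=0$. The following conditions are equivalent.
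\begin{itemize}
\item[\rm(I)] $X$ is geodesic and $\phi$ has a $\lambda$-flow $\sfS$.
\item[\rm(II)] There are $\lambda$-convex bodies with $(M_j,d_{M_j},f_j)\to(X,d,\phi)$.
\item[\rm(III)] There are numbers $\Lambda_j\to+\infty$, $\lambda_j\to\lambda$ and closed connected Riemannian manifolds $N_j\to X$ with $\Ric_{N_j}\ge\lambda_j\Lambda_j$, whose normalized volumes satisfy \eqref{ldp}.
\end{itemize}
In {\rm(II)} the gradient curves of $f_j$ starting at $x_j\to x$ converge to $\sfS_tx$, and in {\rm(III)} the measures $\sfH_{t/\Lambda_j}\delta_{x_j}$ converge to $\delta_{\sfS_tx}$. One can choose $M_j$ of dimension $4$. If $\lambda>0$, one can choose $M_j$ diffeomorphic to a ball and $N_j$ diffeomorphic to a sphere.
\end{theorem}

After multiplying distances by $\Lambda_j^{1/2}$, the manifolds in (III) have $\Ric\ge\lambda_j$. Thus (III) describes the blow-downs of manifolds with a lower Ricci bound and unrestricted dimension. If only finitely many trajectories have to be reproduced, we need neither compactness nor a sign of $\lambda$.

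\begin{theorem}\label{finite}
Let $\lambda\in\R$ and let $\sfS$ be a $\lambda$-flow on an energy space $(X,d,\phi)$, where $X$ is a length space. Let $x_1,\dots,x_k\in X$, let $\mathcal T\subset(0,+\infty)$ be finite and let $\eps>0$. There are a complete Riemannian manifold $(M,g)$ of dimension at most $4$, a smooth function $f$ with $\Hess f\ge\lambda g$, and solutions $m_i:[\min\mathcal T,+\infty)\to M$ of $\dot m=-\nabla f(m)$ such that, for all $i,l$ and $t,t'\in\mathcal T$,
\[
\big|d_M(m_i(t),m_l(t'))-d(\sfS_tx_i,\sfS_{t'}x_l)\big|\le\eps,\qquad \big|f(m_i(t))-\phi(\sfS_tx_i)\big|\le\eps .
\]
\end{theorem}

This is a transfer principle. Consider a closed condition on the distances and energies of finitely many trajectories at finitely many positive times. If it holds for smooth $\lambda$-convex functions on complete manifolds, then it holds for every $\lambda$-flow on a length space.

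Now let $(X,d)$ be a complete separable length space with a probability measure $\mm$ of full support. Then $(\PP_2(X),W_2,\Ent_\mm)$ is a length energy space, compact if $X$ is, and it has a $K$-flow exactly when $X$ is $\RCD(K,\infty)$ \cite{AGS2}. The two theorems therefore give a precise meaning to \textsc{Otto}'s picture \cite{Otto} of the Wasserstein space as a Riemannian manifold, however singular the base is.

\begin{corollary}\label{rcd}
If $X$ is compact and $K\ge0$, then $(X,d,\mm)$ is $\RCD(K,\infty)$ if and only if $(\PP_2(X),W_2,\Ent_\mm)$ is a limit of $K$-convex bodies. For every $K\in\R$ and without compactness, Theorem~\ref{finite} applies to the heat flow of an $\RCD(K,\infty)$ probability space.
\end{corollary}

\begin{remark}
On a compact $\mathrm{CAT}(0)$ space the function $\frac12d^2(o,\cdot)$ has a $1$-flow \cite{AGS}, and so does the entropy on $\PP_2(S^n)$ for $n\ge2$ \cite{DS}. By Theorem~\ref{main}, all these spaces are Gromov--Hausdorff limits of Riemannian metrics on spheres whose Ricci curvature tends to $+\infty$.
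\end{remark}

\begin{remark}
Two natural questions are not settled here. We do not prove the global approximation of Theorem~\ref{main} for $\lambda<0$. Also, Corollary~\ref{rcd} approximates $\PP_2(X)$; it does not decide whether every $\RCD(K,\infty)$ space is itself a measured Gromov--Hausdorff limit of manifolds with Ricci curvature almost bounded below by $K$.
\end{remark}

\paragraph{Aim of the paper: reversing the Eulerian calculus.}
In \cite{DS} a Riemannian structure is given, and the E.V.I.\ is obtained from the action of curves moved by the flow. We start from the E.V.I.\ and use moving curves to build the Riemannian structure. The argument has three parts.
\begin{enumerate}
\item If a vector field $Z$ is fixed, the conditions $Z=-\nabla f$ and $\Hess f\ge\lambda g$ are \emph{linear} in the pair $(g,f)$, and they make sense for degenerate $g$. Solutions can be added and mollified with no loss of convexity.
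\item If $\gamma$ is a Lipschitz curve in $X$, then \eqref{evi} forces the surface $(s,t)\mapsto\sfS_t\gamma(s)$ to be Riemannian, even when $X$ is not. Its metric and its energy solve those linear conditions with $Z=\partial_t$.
\item Finitely many such surfaces are enough to reproduce all the distances of $X$ at all times, provided some of the curves contain pieces of trajectories. We glue the surfaces, thicken them to a manifold, and close its two ends.
\end{enumerate}
For $\phi\equiv0$, the construction reduces to the classical approximation of a length space by a surface around a graph, see \textsc{Cassorla} \cite{Cas}. Metrics which turn a given smooth vector field into a gradient are studied in \cite{BM}. The passage to (III) adapts the idea, found in \textsc{Lott} \cite{Lott}, of producing a weight by collapsing spheres. The implications towards (I) are variants of the known stability results, combined with the link between large deviations and $\Gamma$-convergence of entropies \cite{Mar}. The new part is the construction.

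\paragraph{Plan of the paper.}
Section~2 treats the linear conditions in a smooth setting. In Section~3 we extract smooth solutions of them from a metric $\lambda$-flow. Section~4 contains the proofs of (I)$\Rightarrow$(II) and of Theorem~\ref{finite}. In Section~5 we turn to Ricci curvature and complete the proof of Theorem~\ref{main}.

\section{Gradient pairs in a smooth setting}

\paragraph{Convexity as a linear condition.}
Let $Z$ be a vector field on a manifold. A \emph{gradient pair} consists of a smooth symmetric tensor $g\ge0$ and a smooth function $f$ satisfying the first of the conditions
\begin{equation}\label{pair}
g(Z,\cdot)=-\dd f,\qquad\qquad \mathcal L_Zg\le-2\lambda g .
\end{equation}
If both hold, we call $(g,f)$ a \emph{$\lambda$-pair}. Sums and positive multiples of $\lambda$-pairs are $\lambda$-pairs, and a $\lambda$-pair is a $\lambda'$-pair for $\lambda'\le\lambda$. If $g$ is positive definite, \eqref{pair} means that $Z=-\nabla f$ and $\Hess f=-\frac12\mathcal L_Zg\ge\lambda g$. Since $g(Z,Z)=-Zf$, for $f\ge0$ the Cauchy--Schwarz inequality gives
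\begin{equation}\label{vertical}
\text{$g$-length of a flow line of duration $h$}\ \le\ (h\sup f)^{1/2}.
\end{equation}
On a product $P\times I$, with $I$ an interval, we always take $Z=\partial_t$.

The following pairs will produce boundaries and complete ends. Let $a>0$ and let $\theta>a/2$ be a smooth function with $Z\theta=1$. Fix a smooth nonincreasing function $\chi\ge0$, positive at $a/2$ and vanishing on $[a,+\infty)$. For $\alpha\in\{1,2\}$ set
\begin{equation}\label{wall}
w(\theta):=\frac{e^{-2\lambda\theta}\chi(\theta)}{(\theta-a/2)^\alpha},\qquad g_w:=w(\theta)\,\dd\theta^2,\qquad f_w:=\int_\theta^\infty w(r)\,\dd r .
\end{equation}
We call $(g_w,f_w)$ a \emph{wall}. It is a $\lambda$-pair, it vanishes on $\{\theta\ge a\}$, and $f_w\to+\infty$ as $\theta\downarrow a/2$. Its width $\int_{a/2}^a\sqrt w$ is finite if $\alpha=1$ and infinite if $\alpha=2$.

\paragraph{Stopping a pair in finite time.}
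Multiplication by a cutoff function does not preserve \eqref{pair}. We cut off a derivative of the pair instead.

\begin{lemma}\label{cut}
Let $P$ be a closed manifold, let $\lambda\ge0$, $t_0>0$, and let $(g,f)$ be a $\lambda$-pair on $P\times[t_0,+\infty)$. Suppose that $e^{2\lambda t}f\to0$ and $e^{2\lambda t}g\to g_*$ uniformly as $t\to+\infty$, where $g_*$ is smooth and independent of $t$, and $g_*=0$ if $\lambda>0$. Then $f':=-\partial_tf-2\lambda f$ is nonnegative.

If $f'>0$, there are $\lambda$-pairs $(g_k,f_k)$, each equal to $(g_*,0)$ for large $t$, such that
\[
g_*\le g_k\le g,\qquad 0\le f_k\le f,\qquad g_k\to g\ \text{ locally uniformly},\qquad f_k\to f\ \text{ uniformly}.
\]
\end{lemma}

\begin{proof}
The function $-\partial_tf=g(\partial_t,\partial_t)$ is nonnegative and nonincreasing in $t$. It is thus bounded by $f(t-1)-f(t)$, and tends to $0$ uniformly. Hence $f'\to0$ uniformly and, $g_*$ being nonnegative, $g_*(\partial_t,\cdot)=0$.

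Set $g':=-\partial_tg-2\lambda g\ge0$. By \eqref{pair}, $(g',f')$ is a gradient pair. In particular $f'$ is nonincreasing in $t$, so $f'\ge0$. Omitting the variable in $P$, we have
\[
g(t)=g_*+\int_0^\infty e^{2\lambda r}g'(t+r)\,\dd r,\qquad f(t)=\int_0^\infty e^{2\lambda r}f'(t+r)\,\dd r .
\]
Choose smooth functions $\psi_k$ with $\psi_k=0$ on $[0,1/k]$, $0\le\dot\psi_k\le1$, and $\dot\psi_k=1$ on $[2/k,+\infty)$. Then $(\dot\psi_k(f')g',\psi_k(f'))$ is a gradient pair which vanishes for large $t$. Define
\[
g_k(t):=g_*+\int_0^\infty e^{2\lambda r}\big(\dot\psi_k(f')g'\big)(t+r)\,\dd r,\qquad f_k(t):=\int_0^\infty e^{2\lambda r}\psi_k(f')(t+r)\,\dd r .
\]
This is a gradient pair, and $-\partial_tg_k-2\lambda g_k=\dot\psi_k(f')g'\ge0$ because $\lambda g_*=0$. The stated inequalities are clear. Given $R>t_0$, for large $k$ we have $f'\ge2/k$ on $P\times[t_0,R]$. On this set
\[
g-g_k\le e^{2\lambda(R-t)}g(R)-g_*,\qquad f-f_k\le\tfrac2k\,\sfE_{2\lambda}(R)+e^{2\lambda R}f(R),
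\]
while $f-f_k\le f(R)$ for $t\ge R$. Let $k\to\infty$ and then $R\to\infty$.
\end{proof}

\section{Gradient pairs generated by a flow in a metric setting}

In this section $\lambda\in\R$ and $\sfS$ is a $\lambda$-flow on an energy space $(X,d,\phi)$. We first recall its regularizing effect (compare \cite{MS1}), with a short proof.

\begin{lemma}\label{lip}
If $B\subset X$ is bounded and $0<a<b$, then $\sfS_tx$ and $\phi(\sfS_tx)$ are Lipschitz functions of $(x,t)\in B\times[a,b]$.
\end{lemma}

\begin{proof}
By \eqref{basic} there is $A$ with $\phi(\sfS_rx)\le A$ for $x\in B$, $r\ge a/2$. Let $t\in[a,b]$, $r\in[a/2,a]$ and $0<h\le1$. By contraction, and by \eqref{evi} with both points equal to $\sfS_rx$,
\[
d^2(\sfS_{t+h}x,\sfS_tx)\le e^{2|\lambda|b}d^2(\sfS_{r+h}x,\sfS_rx)\le c\,h\big(\phi(\sfS_rx)-\phi(\sfS_{r+h}x)\big).
\]
The integral of the last bracket over $r\in[a/2,a]$ is at most $Ah$. Hence $d(\sfS_{t+h}x,\sfS_tx)\le Lh$ with a uniform $L$. Together with \eqref{basic}, this proves the first claim.

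Now write \eqref{evi} for the initial point $x':=\sfS_tx$ and the time $h$, divide by $h$ and let $h\downarrow0$. The lower semicontinuity of $\phi$ gives $\phi(x')-\phi(y)\le Ld(x',y)-\frac\lambda2d^2(x',y)$ for all $y\in D(\phi)$. So $\phi$ is Lipschitz on the bounded set of the points $x'$.
\end{proof}

We use the following theorem of \textsc{Kirchheim} \cite{Kir}. If $\Sigma$ is a locally Lipschitz map from an open subset of $\R^2$ to a metric space, then for almost every $z$ the limit $n_z(\xi):=\lim_{\delta\downarrow0}\delta^{-1}d(\Sigma(z+\delta\xi),\Sigma(z))$ exists for all $\xi\in\R^2$ and is a seminorm in $\xi$. The next result is where the E.V.I.\ produces a quadratic form.

\begin{theorem}[Curves sweep out Riemannian surfaces]\label{ribbon}
Let $\gamma:\R\to X$ be Lipschitz. On $\R\times(0,+\infty)$ set $\Sigma(s,t):=\sfS_t\gamma(s)$ and $F:=\phi\circ\Sigma$. Then, almost everywhere, $n^2$ is the quadratic form
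\begin{equation}\label{G}
G=A\,\dd s^2-2\,\partial_sF\,\dd s\,\dd t-\partial_tF\,\dd t^2,\qquad A:=n^2(\partial_s)\le e^{-2\lambda t}|\dot\gamma|^2(s).
\end{equation}
For every $h>0$ and every $1$-Lipschitz $u:X\to\R$ we have, almost everywhere,
\begin{equation}\label{G2}
G(\partial_t,\cdot)=-\dd F,\qquad G(s,t+h)\le e^{-2\lambda h}G(s,t),\qquad \big(\dd(u\circ\Sigma)\big)^2\le G .
\end{equation}
\end{theorem}

\begin{proof}
By Lemma~\ref{lip}, $\Sigma$ and $F$ are locally Lipschitz. Fix a point $z$ where $n_z$ is a seminorm and $F$ is differentiable, and set $q:=\frac12n_z^2$. For $\xi\in\R^2$ and $h>0$, apply \eqref{evi} with $x=\Sigma(z+\delta\xi)$, $y=\Sigma(z)$ and time $\delta h$. Note that $\sfS_{\delta h}x=\Sigma(z+\delta(\xi+h\partial_t))$. Dividing by $\delta^2$ and letting $\delta\downarrow0$, we find
\[
q(\xi+h\partial_t)-q(\xi)\le-h\,\dd F_z(\xi+h\partial_t).
\]
So the right derivative of $q$ at $\xi$ in the direction $\partial_t$ is at most $-\dd F_z(\xi)$. Since $q$ is even, the same inequality at $-\xi$ says that the left derivative at $\xi$ is at least $-\dd F_z(\xi)$. Since $q$ is convex, both derivatives are equal to $-\dd F_z(\xi)$. Integrating in the direction $\partial_t$ yields
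\[
q(\alpha\partial_s+\beta\partial_t)=\alpha^2q(\partial_s)-\alpha\beta\,\partial_sF-\tfrac12\beta^2\,\partial_tF .
\]
This is the formula for $G$, and it gives the first identity in \eqref{G2}. The bound on $A$ and the monotonicity in $t$ follow from \eqref{basic}. The last inequality follows from the definition of $n$.
\end{proof}

\paragraph{Gluing along a graph.}
Let $V$ be a finite subset of $\bigcup_{t>0}\sfS_t(X)$. A \emph{link} $(v,b;v',b')$ consists of two points $v,v'\in V$, two times $b,b'\ge0$, and a unit speed curve from $\sfS_bv$ to $\sfS_{b'}v'$. The length $\ell\ge0$ of this curve is the \emph{length} of the link. We fix finitely many links, and assume that the graph they define on $V$ is connected.

To each link we associate a curve $\gamma:\R\to X$. With $L:=b+\ell+b'$, it equals $v$ for $s\le0$ and $\sfS_sv$ on $[0,b]$, it runs along the given curve on $[b,b+\ell]$, and it equals $\sfS_{L-s}v'$ on $[b+\ell,L]$ and $v'$ for $s\ge L$. It is Lipschitz by Lemma~\ref{lip}.

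Take a cylinder $[-1,L+1]\times S^1$ for each link. For each $v\in V$ take a sphere $P_v$ with one hole for each end of a link at $v$, and a point $p_v\in P_v$. Gluing these pieces we obtain a closed connected oriented surface $P$. Define $\sigma:P\to X$ as $v$ on $P_v$ and as $\gamma(s)$ on each cylinder. From now on
\[
\Sigma(p,t):=\sfS_t\sigma(p),\qquad Q:=P\times[a,+\infty),
\]
where $a>0$ is given. We also fix a Riemannian metric $g_P$ on $P$. The \emph{complexity} of a path in $Q$ is the $g_P$-length of its projection to $P$ plus the number of intervals of monotonicity of $t$ along it.

\begin{proposition}\label{glue}
Let $\eps>0$ and $T>a$, where $T=+\infty$ is allowed if $\lambda\ge0$. There is a $\lambda$-pair $(g,f)$ on $P\times[a/2,+\infty)$, with $f\ge0$, such that:
\begin{itemize}
\item[\rm(a)] $|f-\phi\circ\Sigma|\le\eps$ for $t\le T$, and $f(p_v,\cdot)\equiv0$ if $\phi(v)=0$;
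\item[\rm(b)] for every $1$-Lipschitz $u:X\to\R$ there is a smooth $\bar u$ with $\dd\bar u^2\le g$ everywhere and $|\bar u-u\circ\Sigma|\le\eps$ for $t\le T$;
\item[\rm(c)] for every link and every finite $t\in[a,T]$, a path in $Q$ of $g$-length at most $e^{-\lambda t}\ell+\eps$ joins $(p_v,t+b)$ to $(p_{v'},t+b')$;
\item[\rm(d)] if $\lambda\ge0$, every point of $Q$ is joined to some line $\{p_v\}\times[a,+\infty)$ by a path in $Q$ of $g$-length at most $\max\ell+\eps$.
\end{itemize}
The paths in {\rm(c)} and {\rm(d)} have uniformly bounded complexity.
\end{proposition}

\begin{proof}
For each link, convolve $F$, $u\circ\Sigma$ and the coefficients of $G$ in the variables $(s,t)$. We use the same radial mollifier for all links, of radius $\delta<\min\{1/2,a/4\}$. Call the results $f$, $\bar u$ and $g$. The first two relations in \eqref{G2} are linear, so $(g,f)$ is a $\lambda$-pair. The third gives $\dd\bar u^2\le g$ by Jensen's inequality.

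For $s\le-\delta$ the functions $f$ and $\bar u$ depend only on $t$ and $v$, and $g=-\partial_tf\,\dd t^2$. The same holds for $s\ge L+\delta$, with $v'$ in place of $v$. Hence the pull-backs of these objects to the cylinders extend smoothly over each $P_v$, as objects depending on $t$ alone.

The forms $G$ are bounded when $t$ ranges in a compact subset of $(0,+\infty)$. If $\lambda\ge0$ they are bounded for all $t\ge a/4$, by \eqref{G2}. Since $G$ controls $\dd F$ and $\dd(u\circ\Sigma)$, (a) and (b) hold for small $\delta$, uniformly in $u$. For the last claim in (a), note that $\phi(v)=0$ implies $\phi(\sfS_tv)\equiv0$.

For (c), follow the polygon in the $(s,t)$ plane with vertices
\[
(-1,t+b),\quad(0,t+b),\quad(b,t),\quad(b+\ell,t),\quad(L,t+b'),\quad(L+1,t+b').
\]
Each of its five sides crosses one of the five strips in the definition of $\gamma$. On the first and last strips $\Sigma$ depends only on $t$, on the second only on $t+s$, and on the fourth only on $t-s$. On these strips the direction of the side is therefore null for $G$. On the middle strip $A\le e^{-2\lambda t}$. Mollification mixes different strips only within distance $\delta$ of the four separating lines, so the polygon has $g$-length at most $e^{-\lambda t}\ell+O(\delta)$. It is continued to $p_v$ and $p_{v'}$ at constant time, at no cost.

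For (d), a point of the second or fourth strip is moved along the null direction, forward in time, until $s=0$ or $s=L$. A point of the middle strip is first moved to $s=b$ at constant time. The remaining points are moved directly to $p_v$ or $p_{v'}$ at constant time. The cost is at most $\ell+O(\delta)$.
\end{proof}

\section{E.V.I.\ flows as limits of Riemannian gradient flows}

We now close the end $t=+\infty$ and make the metric positive definite. We assume that $\min\phi=0$ and that $\sfS$ is a $\lambda_+$-flow, where
\begin{equation}\label{cases}
\text{either}\quad\lambda_+>\lambda>0,\qquad\text{or}\quad\lambda_+=\lambda=0\ \text{ and $X$ is compact.}
\end{equation}
The gap between $\lambda_+$ and $\lambda$ will be harmless: if $\sfS_t$ is a $\lambda$-flow of $\phi$ and $c>0$, then
\begin{equation}\label{scale}
\sfS_{ct}\ \text{ is a $c\lambda$-flow of }c\phi .
\end{equation}
Under \eqref{cases}, as $t\to+\infty$, $\sfS_tx$ converges to a minimizer and $\phi(\sfS_tx)\to0$, uniformly on compact sets. In the first case this follows from \eqref{basic}, since minimizers are fixed points of the flow by \eqref{evi}; the minimizer $x_*$ is then unique. In the second case every cluster point of a trajectory is a minimizer by \eqref{basic}, and the distance from a minimizer is nonincreasing, so the trajectory converges. The convergence is uniform because the maps $\sfS_t$ are $1$-Lipschitz.

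\begin{proposition}\label{close}
Assume \eqref{cases}. Let $(g,f)$ be the $\lambda_+$-pair given by Proposition~\ref{glue} with $T=+\infty$, and let $B,T_0<+\infty$. There exist
\begin{itemize}
\item a connected $4$-manifold $Y\supset Q$, with a forward complete vector field $Z$ extending $\partial_t$,
\item a positive definite $\lambda$-pair $(g^\circ,f^\circ)$ on $Y$, with $0\le f^\circ\le\sup f+\eps$,
\item a continuous $\theta:Y\to(a/2,+\infty]$, equal to $t$ on $Q$, with $\{\theta\ge c\}$ compact for $c>a/2$,
\item a map $\Phi:Y\to X$, equal to $\Sigma$ on $P\times[a,T_0]$,
\end{itemize}
with the following properties. Where $\theta$ is finite, it is smooth and $Z\theta=1$. The set $\{\theta=+\infty\}$ is nonempty and $f^\circ$ vanishes on it. Moreover:
\begin{itemize}
\item[\rm(A)] $d(\Phi m,\Phi m')\le d_{g^\circ}(m,m')+6\eps$ and $f^\circ\ge\phi\circ\Phi-2\eps$ on $Y$, and $|f^\circ-f|\le\eps$ on $Q$;
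\item[\rm(B)] for paths in $Q$ of complexity at most $B$, the $g^\circ$-length exceeds the $g$-length by at most $\eps$;
\item[\rm(C)] every point of $\{\theta\ge a\}$ is joined to $Q$, inside this set, by a path of $g^\circ$-length at most $\eps$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: limits as $t\to+\infty$.} The maps $\Sigma(\cdot,t)$ converge uniformly to a map $\Sigma_*:P\to\{\phi=0\}$. Hence $f\to0$ uniformly, and $\bar u(\cdot,t)\to\bar u_*$ uniformly on $P$ and with respect to $u$. The tensor $g$ decreases to a limit $g_*$. As $g$ and $\bar u$ are convolutions of bounded functions, all their derivatives are bounded. So $g_*$ and $\bar u_*$ are smooth, the convergence holds in $C^\infty$, and $\dd\bar u_*^2\le g_*$. If $\lambda>0$, then $\bar u_*\equiv u(x_*)$ and $g=O(e^{-2\lambda_+t})$; integrating $-\partial_tf=g(\partial_t,\partial_t)$ we also get $f=O(e^{-2\lambda_+t})$.

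Thus the first part of Lemma~\ref{cut} applies, and $f'\ge0$. With $\nu:=2\lambda_++1$, add to $(g,f)$ a small multiple of the $\lambda_+$-pair $(\nu e^{-\nu t}\dd t^2,e^{-\nu t})$. The resulting pair $(\tilde g,\tilde f)$ satisfies all the assumptions of Lemma~\ref{cut}, with the same $g_*$. We take the multiple so small that $\tilde f\le f+\eps/2$, and that lengths of paths of complexity at most $B$ grow by at most $\eps/2$.

Choose $T_1>\max\{T_0,a\}$ such that $|\bar u-\bar u_*|\le\eps$ for $t\ge T_1$ and all $u$. Let $\beta:\R\to\R$ be smooth, with $\beta=0$ on $[-\eps,\eps]$, $0\le\dot\beta\le1$ and $|\beta(r)-r|\le2\eps$. Set $\hat u:=\bar u_*+\beta(\bar u-\bar u_*)$. At each point $\dd\hat u$ is a convex combination of $\dd\bar u$ and $\dd\bar u_*$. Therefore
\begin{equation}\label{test}
\dd\hat u^2\le g,\qquad|\hat u-u\circ\Sigma|\le3\eps,\qquad\text{and}\qquad \hat u=\bar u_*,\quad\dd\hat u^2\le g_*\quad\text{for }t\ge T_1 .
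\end{equation}

\emph{Step 2: the ambient manifold.} If $\lambda=0$, let $Y_0:=P\times\R^2$, with points $(p,z)$, and
\[
t:=-\log|z|,\qquad Z:=-z\cdot\partial_z,\qquad (g_0,f_0):=\big(g_P+|\dd z|^2,\tfrac12|z|^2\big).
\]
We identify $Q$ with a subset of $\{\arg z=0\}$. If $\lambda>0$, let $Y_0:=\R^4$, with points $z$, and
\[
t:=-\lambda^{-1}\log|z|,\qquad Z:=-\lambda z\cdot\partial_z,\qquad (g_0,f_0):=\big(|\dd z|^2,\tfrac\lambda2|z|^2\big).
\]
Since $P$ is orientable, we can embed a collar $P\times[-1,1]$ in the unit sphere $S^3$. This gives coordinates $(p,y,t)$ on the cone over the collar, and we identify $Q$ with a subset of $\{y=0\}$.

In both cases $(g_0,f_0)$ is a positive definite $\lambda$-pair. We pull back functions and tensors through the coordinates $(p,t)$. Paths in $Q$ of complexity at most $B$ have bounded $g_0$-length. So do, within $\{|z|\le1\}$, the straight segments in the variable $z$, the circles $|z|=\text{const}$ at fixed $p$ when $\lambda=0$, and the $y$-lines when $\lambda>0$. Fix $\kappa>0$ such that all these paths have $\kappa g_0$-length at most $\eps/2$, and $\kappa f_0\le\eps/2$ on $\{|z|\le1\}$.

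\emph{Step 3: truncation.} Lemma~\ref{cut} provides a $\lambda$-pair $(\hat g,\hat f)$ and $T_2>T_1$ such that $(\hat g,\hat f)=(g_*,0)$ for $t\ge T_2$, $\hat f\ge0$, and
\begin{equation}\label{hat}
g_*\le\hat g\le\tilde g,\qquad f-\eps\le\hat f\le\tilde f,\qquad g\le\hat g+\kappa g_0\quad\text{for }a/2\le t\le T_1 .
\end{equation}
If $\lambda=0$ set $\theta:=t$. If $\lambda>0$ set $\theta:=t-\tau(z/|z|)$, where $\tau:S^3\to[0,T_2]$ is smooth and equals $T_2$ outside $P\times(-\frac12,\frac12)$; on the collar we require that $\tau$ is a nondecreasing function of $|y|$, vanishing at $y=0$. Put $\theta:=+\infty$ at $z=0$, and $Y:=\{\theta>a/2\}$.

When $\lambda>0$, all points of $Y$ with $t\le T_2$ lie over $P\times(-\frac12,\frac12)$, and $g_*=0$. So in both cases $(\hat g,\hat f)$ and $\hat u$ extend smoothly to the whole of $Y$, as $(g_*,0)$ and $\bar u_*$ on $\{t\ge T_2\}$. Define
\[
(g^\circ,f^\circ):=(\hat g,\hat f)+\kappa(g_0,f_0),\qquad
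\Phi:=\begin{cases}\Sigma(p,t)&\text{if }t<T_2,\\ \Sigma_*(p)&\text{if }t\ge T_2,\end{cases}
\]
where $\Sigma_*$ stands for the constant $x_*$ if $\lambda>0$.

By \eqref{test} and \eqref{hat}, $\dd\hat u^2\le g^\circ$ and $|\hat u-u\circ\Phi|\le3\eps$ on $Y$. The choice $u=d(\Phi m,\cdot)$ gives the first inequality in (A). The rest of (A), and (B), follow from \eqref{hat} and the choice of $\kappa$.

We check (C). A point of $\{t\ge T_2+a\}$ is joined to $Q$ by a straight segment in $z$ inside this set. Any other point of $\{\theta\ge a\}$ is joined to $Q$ along a circle if $\lambda=0$, and by decreasing $|y|$ if $\lambda>0$. These paths stay in $\{\theta\ge a\}$ and have zero $\hat g$-length.
\end{proof}

\begin{theorem}\label{approx}
Let $\lambda\ge0$, let $(X,d,\phi)$ be as in Theorem~\ref{main}, and assume {\rm(I)}. For every $\eps\in(0,1)$ there are a $4$-dimensional $\lambda$-convex body $M=\{f_M\le C\}$, with $\min f_M=0$ and $C\ge1/\eps$, and a map $\Phi:M\to X$ such that
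\begin{equation}\label{ap1}
\big|d(\Phi m,\Phi m')-d_M(m,m')\big|\le c\eps,\qquad f_M(m)\ge\phi(\Phi m)-c\eps\qquad\forall\,m,m'\in M,
\end{equation}
\begin{equation}\label{ap2}
\forall\,x\in X\quad\exists\,m\in M:\qquad d(\Phi m,x)\le c\eps,\qquad f_M(m)\le(1+\eps)\phi(x)+c\eps .
\end{equation}
Here $c$ depends only on the diameter of $X$. If $\lambda>0$, then $M$ is diffeomorphic to a ball.
\end{theorem}

\begin{proof}
Replace $\phi$ by $(1+\eps)\phi$. By \eqref{scale} we are in the situation \eqref{cases}, and it suffices to prove \eqref{ap1} and \eqref{ap2} without the factor $1+\eps$.

\emph{Choice of the graph.} Fix $a>0$ so small that
\begin{equation}\label{a}
\sup_x d(\sfS_ax,x)\le\eps,\qquad a\Big(2+\sup_x\phi(\sfS_{a/2}x)\Big)\le\eps^2 .
\end{equation}
The first condition can be met by compactness and contraction. For the second, take a finite $r$-dense set $\{y_i\}\subset D(\phi)$ with $r<\eps$; then \eqref{basic} gives $a\,\phi(\sfS_{a/2}x)\le a\max_i\phi(y_i)+r^2$.

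Next fix $\eta>0$ with $\eta\le\eps^2$ and $\eta^2\le a\eps$. Choose a finite $\eta$-dense set $V\subset\bigcup_{t>0}\sfS_t(X)$ which contains an $\eps$-dense subset $V_0$ of $\{\phi=0\}$. Choose an integer $k\ge1$ such that $d(\sfS_{ka}v,V_0)\le2\eps$ for all $v\in V$. We use two kinds of links, with geodesics as connecting curves:
\begin{itemize}
\item $(v,0;v',0)$, for all $v,v'\in V$ with $d(v,v')\le3\eps$;
\item $(v,ia;v',0)$, for all $v\in V$ and $1\le i\le k$, where $v'\in V$ is chosen with $d(\sfS_{ia}v,v')\le2\eps$, and $v'\in V_0$ if $i=k$.
\end{itemize}
Divide a geodesic between $v,v'\in V$ into pieces of length at most $\eps$, and move the division points to $V$. This gives a chain of links of the first kind, of total length at most $d(v,v')+c\eps$, with at most $c/\eps$ links. In particular the graph is connected.

Apply Proposition~\ref{glue} with $T=+\infty$ and accuracy $\eps^2$, and set $m_v:=(p_v,a)$. By (c), $m_v$ and $m_{v'}$ are joined in $Q$ by a path of $g$-length at most $d(v,v')+c\eps$.

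\emph{Every point of $Q$ is close to some $m_v$.} By (d) it is enough to consider a point $(p_v,t)$. If $t<(k+1)a$, lower $t$ to the nearest value $(i+1)a$ with $0\le i<k$. This costs at most $\eps$, by \eqref{vertical} and \eqref{a}. If $i\ge1$, a link of the second kind then leads to some $m_{v'}$. If $t\ge(k+1)a$, the link with $i=k$ leads to $(p_{v'},t-ka)$ with $v'\in V_0$. The line over $p_{v'}$ has zero $g$-length, since $f$ vanishes on it, and we follow it to $m_{v'}$. In all cases the total $g$-length is at most $c\eps$.

\emph{The body.} All the paths used so far have complexity bounded by some $B$. Apply Proposition~\ref{close} with this $B$, with $T_0=2a$ and with accuracy $\eps$. Add to $(g^\circ,f^\circ)$ a multiple of the wall \eqref{wall} with $\alpha=1$, so small that its width is at most $\eps$. We obtain a positive definite $\lambda$-pair $(g_M,f_M)$ on $Y$, so that $\Hess f_M\ge\lambda g_M$.

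Take $C>\max\{\sup f^\circ,1/\eps\}$ and $M:=\{f_M\le C\}$. This set is compact, contains $\{\theta\ge a\}$ and is forward invariant. The value $C$ is regular, because $Zf_M=-g_M(Z,Z)<0$ where $\theta$ is finite. If $\lambda>0$, then $M\subset\R^4$ is star-shaped with boundary transverse to the rays, hence a ball.

Following $Z$ for a time $a/2$ takes any $m\in M$ to $\{\theta\ge a\}$. The cost is at most $2\eps$, by \eqref{vertical}, \eqref{a} and the choice of the wall. On $\{\theta\ge a\}$ we have $g_M=g^\circ$. So (C), (B) and the paths above show that $M$ is connected and
\[
\min_{v\in V}d_M(m,m_v)\le c\eps\quad\forall\,m\in M,\qquad d_M(m_v,m_{v'})\le d(v,v')+c\eps .
\]
On the other hand $d(\Phi m,\Phi m')\le d_M(m,m')+6\eps$ by (A), and $\Phi m_v=\sfS_av$ is $\eps$-close to $v$. Hence $\Phi m$ is $c\eps$-close to $v$ when $m_v$ is the nearest vertex to $m$. This proves the first inequality in \eqref{ap1}; the second is contained in (A).

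Finally, given $x\in X$, choose $v\in V$ with $d(v,x)\le\eta$. Then $d(\Phi m_v,x)\le2\eps$, and by \eqref{basic}
\[
f_M(m_v)\le\phi(\sfS_av)+2\eps\le\phi(x)+\frac{\eta^2}{2a}+2\eps\le\phi(x)+3\eps .\qedhere
\]
\end{proof}

As $\eps\downarrow0$, the maps $\Phi$ realize a Gromov--Hausdorff convergence, and \eqref{ap1}, \eqref{ap2} give \eqref{gamma}. This proves (I)$\Rightarrow$(II).

\begin{proof}[Proof of Theorem~\ref{finite}]
It suffices to obtain errors bounded by a fixed multiple of $\eps$.

If $\lambda>0$, the contraction semigroup $\sfS$ has a fixed point, which minimizes $\phi$ by \eqref{evi}. We subtract the minimum from $\phi$. We also apply \eqref{scale} with $c>1$ close to $1$; by Lemma~\ref{lip} this changes the prescribed distances and energies by at most $\eps$. So in this case we may assume \eqref{cases}. If $\lambda\le0$ we set $\lambda_+:=\lambda$.

Fix $a<\frac12\min\mathcal T$ and let $V$ consist of the points $v_i:=\sfS_ax_i$. For all $i,l$ and $t,t'\in\mathcal T$ take a link $(v_i,t-2a;v_l,t'-2a)$. Its curve joins $\sfS_{t-a}x_i$ to $\sfS_{t'-a}x_l$. Since $X$ is a length space, for small $a$ we can require that its length satisfies
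\[
e^{-\lambda_+a}\ell\le d(\sfS_tx_i,\sfS_{t'}x_l)+\eps .
\]
Apply Proposition~\ref{glue} to the $\lambda_+$-flow, with $T=\max\mathcal T$ if $\lambda\le0$ and $T=+\infty$ if $\lambda>0$. Set $m_i(t):=(p_{v_i},t-a)$. These are integral curves of $\partial_t$ in $Q$, and $\Sigma(m_i(t))=\sfS_tx_i$. By (c), used at time $a$, the points $m_i(t)$ and $m_l(t')$ are joined by a path of $g$-length at most $d(\sfS_tx_i,\sfS_{t'}x_l)+2\eps$.

If $\lambda\le0$, take $M:=P\times(a/2,+\infty)$. Add to $(g,f)$ the wall \eqref{wall} with $\theta=t$ and $\alpha=2$, and a small multiple of the $0$-pair $(g_P+\dd t^2,-t)$. The result is a $\lambda$-pair whose metric is positive definite and complete. The finitely many paths above give the upper bounds on the distances, (b) gives the lower bounds, and (a) gives the energies.

If $\lambda>0$, take for $M$ the manifold $Y$ of Proposition~\ref{close}, with $T_0=\max\mathcal T$ and with $B$ bounding the complexity of those paths. Add to $(g^\circ,f^\circ)$ the wall with $\alpha=2$. The metric is complete because the sets $\{\theta\ge c\}$ are compact, and the estimates follow from (a), (A) and (B).
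\end{proof}

\section{E.V.I.\ flows as limits of heat flows under lower Ricci bounds}

It remains to construct the manifolds in (III), and to pass to the limit in (II) and (III). The manifolds are thin convex hypersurfaces of high dimension lying over the bodies of Theorem~\ref{approx}.

\begin{lemma}\label{hyper}
Let $M=\{f\le C\}$ be a $\lambda$-convex body, with $\lambda\ge0$ and $\min f=0<C$. For $r>0$ and an integer $q\ge2$ set
\[
N:=\Big\{(x,y)\in M\times\R^{q+1}:\ \tfrac12|y|^2+\tfrac{r^2}Cf(x)=r^2\Big\},\qquad\Lambda:=\frac q{2C},\qquad f^C:=-C\log\Big(1-\frac fC\Big).
\]
There are $r_0,c>0$, depending only on the body, such that the following holds for $r\le r_0$. The set $N$ is a closed connected manifold, and
\begin{equation}\label{ric}
\Ric_N\ge\frac{1-1/q}{1+cr^2}\,\lambda\Lambda-c .
\end{equation}
The projection $\pi:N\to M$ is onto and changes distances by at most $8r$. For fixed $r$ and every nonempty open $U\subset M$, the normalized volume $\mm$ of $N$ satisfies
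\begin{equation}\label{laplace}
\lim_{q\to\infty}-\Lambda^{-1}\log\mm(\pi^{-1}U)=\inf_Uf^C .
\end{equation}
If $\lambda>0$, then $N$ is diffeomorphic to a sphere.
\end{lemma}

\begin{proof}
Let $\Psi(x,y):=\frac12|y|^2+\frac{r^2}Cf(x)$. On $N$ we have
\[
0<|\nabla\Psi|^2=2r^2\Big(1-\frac fC\Big)+\frac{r^4}{C^2}|\nabla f|^2\le2r^2(1+cr^2),
\]
so $N$ is a smooth closed hypersurface. For small $r$ the eigenvalues of $\Hess\Psi$ lie in $[\lambda r^2/C,1]$. The same is true for its restriction $H$ to $TN$. Moreover $\operatorname{tr}H\ge q$, because $TN$ meets the factor $\R^{q+1}$ in dimension at least $q$. For a unit vector $\xi\in TN$, the Gauss equation gives
\[
\Ric_N(\xi,\xi)\ge-c+\frac{\operatorname{tr}H\ H(\xi,\xi)-|H\xi|^2}{|\nabla\Psi|^2}\ge-c+\frac{(q-1)\lambda r^2}{C\,|\nabla\Psi|^2}.
\]
Here $c$ bounds one Ricci and one sectional curvature of $M\times\R^{q+1}$, so it does not depend on $q$. This proves \eqref{ric}. If $\lambda>0$, the only critical point of $\Psi$ in $\{\Psi\le r^2\}$ is a nondegenerate minimum, so $N$ is a sphere.

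The fibre of $\pi$ over $x$ is a sphere of radius $\rho(x):=r\sqrt{2(1-f(x)/C)}\le\sqrt2\,r$. Along a geodesic of $M$ the function $\rho$ is concave, so its variation is at most $2\sqrt2\,r$. Lift a shortest geodesic with $y/|y|$ constant, and then move inside one fibre. This joins any two points of $N$ with additional length at most $8r$. Since $\pi$ is $1$-Lipschitz, the claim on distances follows.

Over the interior of $M$ the metric of $N$ is $g+\dd\rho^2+\rho^2g_{S^q}$. Hence $\pi_\#\mm$ is proportional to $e^{-\Lambda f^C}(1+|\nabla\rho|^2)^{1/2}\,\mathrm{vol}_g$. The factor $(1+|\nabla\rho|^2)^{1/2}$ is positive, integrable and independent of $q$, and $\min f^C=0$. So \eqref{laplace} is Laplace's principle.
\end{proof}

The following form of the stability of the E.V.I.\ covers both (II) and (III).

\begin{lemma}\label{stab}
Let $(X,d,\phi)$ and $(X_j,d,\phi_j)$ be energy spaces contained in one compact metric space, and let $\sfS^j$ be a $\lambda_j$-flow of $\phi_j$, with $\lambda_j\to\lambda$. Assume that \eqref{gamma} holds at every $x\in X$. Assume also that, whenever $x_j\to x\in X$ and $t>0$, all the cluster points of $\sfS^j_tx_j$ belong to $X$. Then $\phi$ has a $\lambda$-flow $\sfS$, and $\sfS^j_tx_j\to\sfS_tx$.
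\end{lemma}

\begin{proof}
Fix a free ultrafilter. For $x\in X$ choose $x_j\to x$, and let $\sfS_tx\in X$ be the limit of $\sfS^j_tx_j$ along the ultrafilter. By \eqref{basic} it does not depend on the choice of $x_j$, and $\sfS$ is a semigroup of $e^{-\lambda t}$-Lipschitz maps.

Write \eqref{evi} for $\sfS^j$, with a sequence $y_j\to y$ such that $\phi_j(y_j)\to\phi(y)$. The first condition in \eqref{gamma} passes to subsequences, so in the limit we obtain \eqref{evi} for $\sfS$. Since $\phi\ge0$, it follows that $\limsup_{t\downarrow0}d(\sfS_tx,y)\le d(x,y)$ for all $y$ in the dense set $D(\phi)$. Hence $\sfS_tx\to x$ as $t\downarrow0$, and the trajectories are continuous. So $\sfS$ is a $\lambda$-flow. By uniqueness it does not depend on the ultrafilter, and the whole sequence converges.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
\emph{(I)$\Rightarrow$(III).} Let $M_j=\{f_j\le C_j\}$ be given by Theorem~\ref{approx} with $\eps=1/j$. We have $f_j^{C_j}\ge f_j$. Since $C_j\to+\infty$, the difference tends to $0$ along sequences of points where $f_j$ stays bounded. Thus \eqref{gamma} holds for the functions $f_j^{C_j}$ too. Equivalently,
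\begin{equation}\label{balls}
\phi(x)=\lim_{r\downarrow0}\liminf_j\inf_{B_r(x)\cap M_j}f_j^{C_j}=\lim_{r\downarrow0}\limsup_j\inf_{B_r(x)\cap M_j}f_j^{C_j}\qquad\forall\,x\in X .
\end{equation}
Cover $M_j$ by $n_j$ nonempty open sets of diameter at most $1/j$. In Lemma~\ref{hyper} choose first $r_j\le1/j$ small, and then $q_j$ large, so that $\Ric_{N_j}\ge(\lambda-1/j)\Lambda_j$, $\Lambda_j\ge j(1+\log n_j)$, and \eqref{laplace} holds up to an error $1/j$ for every set of the cover. Then $N_j\to X$. The volume of a ball of $\hat X$ is bounded below by that of the preimage of any set of the cover lying in a slightly smaller ball. It is bounded above by the sum over the sets lying in a slightly larger ball. Therefore \eqref{balls} gives \eqref{ldp}.

\emph{(II)$\Rightarrow$(I).} A compact limit of length spaces is geodesic. Lemma~\ref{stab}, applied in $\hat X$, gives the $\lambda$-flow and the convergence of the gradient curves.

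\emph{(III)$\Rightarrow$(I).} Again $X$ is geodesic. We apply Lemma~\ref{stab} in the compact space $(\PP_2(\hat X),W_2)$. We identify $X$ with the set of the Dirac masses $\delta_x$, $x\in X$, and take
\[
X_j:=\PP_2(N_j),\qquad\phi_j:=\Lambda_j^{-1}\Ent_{\mm_j}\ge0 .
\]
By \cite[Theorems~5.1 and~3.3]{DS}, on a closed connected manifold with $\Ric\ge K$ the heat flow is a $K$-flow of the entropy. By \eqref{scale}, $\sfH_{t/\Lambda_j}$ is then a $\lambda_j$-flow of $\phi_j$.

If $\mu_j\to\delta_x$, then $\mu_j(B_r(x))\to1$ for every $r>0$. By Jensen's inequality,
\[
\Ent_{\mm_j}(\mu_j)\ge-\mu_j(B_r(x))\log\mm_j(B_r(x))-\log2 .
\]
With \eqref{ldp}, this proves the first condition in \eqref{gamma}. For the second, take the normalized restriction of $\mm_j$ to $B_{r_j}(x)$, with $r_j\downarrow0$ slowly enough. Its entropy is $-\log\mm_j(B_{r_j}(x))$.

It remains to check the condition on cluster points. By contraction we may start from Dirac masses $\delta_{x_j}$ with $x_j\to x$. If $\Ric\ge K$, the local Poincar\'e inequality \cite[Theorem~4.7.2]{BGL} bounds the variance of a $1$-Lipschitz function under $\sfH_s\delta_x$ by $2\sfE_{-2K}(s)$. For $K=\lambda_j\Lambda_j$ and $s=t/\Lambda_j$ this bound equals $2\sfE_{-2\lambda_j}(t)/\Lambda_j$, which tends to $0$. So every Lipschitz function on $\hat X$ has zero variance under any cluster point of $\sfH_{t/\Lambda_j}\delta_{x_j}$. Such a measure is a Dirac mass, and it is supported in $X$ because $N_j\to X$. Lemma~\ref{stab} now gives (I) and the convergence of the heat flows.
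\end{proof}

\end{document}
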